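# Spectra and principal components of REML estimators in high-dimensional random effects models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting spectral behavior of restricted maximum likelihood (REML) estimators of multivariate variance components when the number of traits is proportional to the sample size. We identify the bulk eigenvalue distribution, the dimension of the estimated null space, the spectral edges, and the number, locations and eigenvector projections of outliers. All are read off from the solution of the REML score equations for an explicit family of operators. The results cover balanced nested designs of any depth, at every aspect ratio below the threshold where REML ceases to exist. They also cover crossed, twin and unbalanced designs, where the likelihood is not convex, at aspect ratios below a constant. The proof rests on an operator norm bound for equivariant Gaussian matrix functions that are Lipschitz only in Hilbert–Schmidt norm.

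## 1. Introduction

Consider a half-sib breeding experiment in which $p$ traits are recorded for offspring $l$ of dam $j$ and sire $i$:
$$y_{i,j,l}=\mu+\alpha_i+\beta_{i,j}+\varepsilon_{i,j,l}\in\mathbb R^p. \tag{1.1}$$
The three effects are independent centered Gaussian vectors with covariances $\Sigma_1,\Sigma_2,\Sigma_3$. The leading eigenvectors of the genetic component $\Sigma_1$ are the trait combinations that respond most to selection. Its null space consists of the combinations that cannot respond.

When $p$ is comparable to the sample size, there is a detailed spectral theory for MANOVA estimators of these matrices. Fan and Johnstone described their bulk and edges [FJ19, FJ22]. Fan, Johnstone and Sun described their outliers and eigenvectors for spherical-plus-spikes covariances [FJS18], and Fan, Sun and Wang allowed a general bulk [FSW21].

The standard estimator in quantitative genetics, however, is REML, which maximizes a likelihood subject to $\Sigma_r\succeq0$. Its analysis was left open in [FJS18]. Pavlyshyn, Johnstone and Sztepanacz [PJS22] found by simulation that in (1.1) it is substantially biased for both the leading eigenvalues and the dimension of the null space, and they asked for asymptotic approximations. Xie and Johnstone [XJ26] recently noted that a comprehensive spectral theory is still missing. The high-dimensional REML theory of [JLPYZ16] concerns a single trait. In the balanced one-way design REML has a closed form [Ame85, AAO86], but none is known for (1.1).

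We give such a theory, with four main conclusions.

**Eigenvalue dispersion.** The REML eigenvalue distribution has a deterministic limit, found by solving the score equations in a free probability space. In nested designs the population covariances may be arbitrary and need not commute.

**Null space.** The fraction of REML eigenvalues exactly equal to zero converges to the mass of this limit at zero.

**Outliers and eigenvectors.** For a regular population bulk without spikes, no eigenvalue leaves the limiting support. With spikes, the outliers and their eigenvector projections converge to those of one deterministic operator.

**Aliasing.** An environmental spike of size $\theta$ can produce a spurious genetic eigenvalue of order $\theta$. For MANOVA the corresponding order is $\sqrt\theta$.

Section 2 specifies the designs and covariances allowed, and Section 3 states the results. We treat first-order limits only. Outside nested designs, our results require a small constant aspect ratio and boundedly many strata.

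Proofs are in Section 4 and Appendix A. Resolvent methods are unavailable because REML is an implicit, non-smooth function of the data. We instead express it as the fixed point of a contraction in Hilbert–Schmidt norm, as is classical for variational inequalities [LS67]. In nested designs this uses the convexity exploited by Calvin and Dykstra [CD91]. In other designs we prove separately that the fixed point is the global optimum.

Such a contraction determines the bulk but does not control individual eigenvalues. Strong convergence of Gaussian matrices [HT05] has been transferred to implicitly defined matrices through operator norm estimates [GS09, JNP26]. That route is obstructed here, since the positive part of a matrix is not Lipschitz in operator norm uniformly in the dimension [Kat73]. We use rotational symmetry instead (Lemma 4.3). The proof of that lemma adapts the Fock space form of Haagerup's inequality [Haa79, Boż99] to finite matrices and combines it with a De Giorgi–Nash type iteration. Our description of spikes by finite-rank operators is related to [Shl18, CHS18].

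**Notational conventions.** We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm, and $\operatorname{tr}=p^{-1}\operatorname{Tr}$. For a tuple, $\|\cdot\|$ is the maximum over components, and squared Hilbert–Schmidt norms are summed. Real functions act on self-adjoint operators by functional calculus, and on tuples componentwise. In particular $x_\pm=\max(\pm x,0)$. The letter $Q$ denotes a noncommutative polynomial.

## 2. Model

We observe
$$Y=X\beta+U_1\alpha_1+\dots+U_k\alpha_k\in\mathbb R^{n\times p}.$$
The matrices $X,U_1,\dots,U_k$ are known, $U_k=\mathrm{Id}_n$, and the $\alpha_r$ are independent with i.i.d. $\mathcal N(0,\Sigma_r)$ rows.

Let $\pi$ be the projection onto $\operatorname{col}(X)^\perp$. We call the design *stratified* if $\pi=\pi_1+\dots+\pi_m$ for mutually orthogonal projections $\pi_t$, of ranks $d_t$, such that
$$\pi U_rU_r'\pi=\sum_{t=1}^m\kappa_{tr}\pi_t .$$
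Then $\kappa_{tr}\ge0$ and $\kappa_{tk}=1$. For identifiability we require the matrix $\kappa$ to have rank $k$.

Every balanced classification design of [FJS18, Section 5] is stratified. So are studies combining identical and fraternal twins, and one-way designs with several group sizes, when a mean is fitted for each type of family. The design is *nested* if $m=k$ and $\kappa_{tr}=c_r\mathbf 1\{t\le r\}$ with $c_r>0$. The balanced version of (1.1) is nested with $k=3$.

For $A=(A_1,\dots,A_k)$ put $\Gamma_t(A)=\sum_r\kappa_{tr}A_r$. The mean squares are
$$S_t=Y'\pi_tY/d_t=\Gamma_t(\Sigma)^{1/2}\,W_t\,\Gamma_t(\Sigma)^{1/2},\qquad W_t=Z_tZ_t'/d_t, \tag{2.1}$$
where the $Z_t\in\mathbb R^{p\times d_t}$ have independent $\mathcal N(0,1)$ entries. Set $a_t=d_t/\sum_sd_s$. The REML estimator $\widehat\Sigma$ is the global minimizer of
$$\mathcal L(A)=\sum_ta_t\big(\log\det\Gamma_t(A)+\operatorname{Tr}\Gamma_t(A)^{-1}S_t\big)$$
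over tuples with $A_r\succeq0$ and every $\Gamma_t(A)$ invertible. The gradient of $\mathcal L$ is
$$G_r(A;S)=\sum_ta_t\kappa_{tr}\,\Gamma_t(A)^{-1}\big(\Gamma_t(A)-S_t\big)\Gamma_t(A)^{-1}. \tag{2.2}$$
Any minimizer satisfies the *score equations*
$$A_r\succeq0,\qquad G_r(A;S)\succeq0,\qquad G_r(A;S)A_r=0\qquad(1\le r\le k). \tag{2.3}$$
These equations make sense in any unital $C^*$-algebra. For limiting operators we read them with $\lim a_t$ in place of $a_t$.

**Assumption 2.1.** The matrix $\kappa$, an integer $L\ge1$, and $L\times L$ matrices $\Theta_r\succeq0$ are fixed as $p\to\infty$. For a constant $C_0$:

(a) (Design) $p/d_t\to\gamma_t\in(0,\infty)$ and $a_t\ge1/C_0$.

(b) (Covariances) $\Sigma_r=\Sigma_r^\circ+V\Theta_rV'$, where $V'V=\mathrm{Id}_L$, $\Sigma_r^\circ\succeq0$, $\Sigma_k^\circ\succeq\mathrm{Id}/C_0$, and $\|\Sigma_r\|\le C_0$.

(c) (Bulk) $\operatorname{tr}Q(\Sigma^\circ)$ converges for every $Q$.

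Part (c) always holds along a subsequence.

Let $(\mathcal A,\tau)$ be the unital $C^*$-algebra with faithful trace generated by freely independent families $\sigma=(\sigma_1,\dots,\sigma_k),\ w_1,\dots,w_m$. Here $\sigma$ has the moments in (c), and $w_t$ has the Marcenko–Pastur law with mean 1 and variance $\gamma_t$. Let $\mathcal M$ be the von Neumann algebra that $\mathcal A$ generates on $L^2(\mathcal A,\tau)$, and let $\Omega\in L^2(\mathcal A,\tau)$ be the unit. The limiting mean squares are
$$s_t=\Gamma_t(\sigma)^{1/2}\,w_t\,\Gamma_t(\sigma)^{1/2}.$$

To include the spikes, let $\mathcal A$ act on the second factor of $\mathcal H=\mathbb C^L\otimes L^2(\mathcal A,\tau)$. Define $\mathbf V:\mathbb C^L\to\mathcal H$ by $\mathbf Ve=e\otimes\Omega$, and set
$$\boldsymbol\Sigma_r=\sigma_r+\mathbf V\Theta_r\mathbf V^*,\qquad \mathbf S_t=\Gamma_t(\boldsymbol\Sigma)^{1/2}\,w_t\,\Gamma_t(\boldsymbol\Sigma)^{1/2}.$$

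When the $\sigma_r$ are scalars, these operators act on a tree. The space $L^2(\mathcal A,\tau)$ is then $\ell^2$ of the words in $m$ letters, $\Omega$ is the empty word, and $w_t=(1+\sqrt{\gamma_t}\ell_t)(1+\sqrt{\gamma_t}\ell_t)^*$, where $\ell_t$ prepends the letter $t$.

Our statements about individual eigenvalues need a regular bulk.

**Assumption 2.2.**

(a) For every $Q$, $\|Q(\Sigma^\circ)\|\to\|Q(\sigma)\|$ and $V'Q(\Sigma^\circ)V\to\tau(Q(\sigma))\mathrm{Id}_L$.

(b) The matrices $D_r=(\Sigma_k^\circ)^{-1/2}\Sigma_r^\circ(\Sigma_k^\circ)^{-1/2}$ are diagonal in a common orthonormal basis. The set $\{1,\dots,p\}$ splits into intervals of length at least $p/C_0$. On each interval, the diagonal of each $D_r$ is monotone and satisfies $|D_r(i)-D_r(j)|\le C_0(|i-j|/p)^\omega$, for a fixed $\omega\in(0,1)$.

This assumption holds for all spike directions in the spherical-plus-spikes model of [FJS18]. When $k=2$, the diagonal form and the monotonicity in (b) can always be arranged, whether or not $\Sigma_1^\circ$ and $\Sigma_2^\circ$ commute.

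We work under Assumption 2.1 in one of two regimes.

- **(N)** The design is nested and $\gamma_k<1$.
- **(G)** The design is stratified, Assumption 2.2 holds, and $\max_t\gamma_t\le\gamma_*$.

The constant $\gamma_*\in(0,1)$ depends only on $\kappa,L,C_0,\omega$. In a nested design $\mathcal L$ is unbounded below when $p>d_k$. Thus (N) covers every aspect ratio at which REML exists, apart from the endpoint $\gamma_k=1$.

## 3. Eigenvalues and eigenvectors of REML estimators

In regime (G), uniqueness of an operator solution below means uniqueness within norm distance $\varepsilon_*$ of the population parameter $\sigma$ or $\boldsymbol\Sigma$. Here $\varepsilon_*>0$ depends only on $\kappa$ and $C_0$. The estimator $\widehat\Sigma$ is always the global optimum.

**Theorem 3.1 (Bulk law).** *In regime (N) or (G), the score equations with data $s$ have a unique solution $\hat\sigma\in\mathcal M^k$. Almost surely, $\widehat\Sigma$ exists and is unique for large $p$, its norm stays bounded, and for every $Q$,*
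$$\operatorname{tr}Q(\widehat\Sigma,\Sigma,S)\to\tau\big(Q(\hat\sigma,\sigma,s)\big).$$
*In particular, the eigenvalue distribution of $\widehat\Sigma_r$ converges weakly to the law $\mu_r$ of $\hat\sigma_r$.*

The joint statement also gives the limits of losses such as $\operatorname{tr}(\widehat\Sigma_r-\Sigma_r)^2$. Weak convergence does not determine the number of exact zeros, which is the null space estimate studied in [PJS22]. The next result does.

**Theorem 3.2 (Null space).** *In the setting of Theorem 3.1, suppose every $\gamma_t<1$. Then $\mu_r$ has no atom in $(0,\infty)$, and almost surely*
$$p^{-1}\dim\ker\widehat\Sigma_r\to\mu_r(\{0\}).$$

We now turn to individual eigenvalues.

**Theorem 3.3 (Edges and outlier locations).** *Consider regime (G), or regime (N) with Assumption 2.2. Then $\hat\sigma_r\in\mathcal A$. The score equations with data $\mathbf S$ have a unique bounded solution $\widehat{\boldsymbol\Sigma}$ on $\mathcal H$ such that every $\widehat{\boldsymbol\Sigma}_r-\hat\sigma_r$ is Hilbert–Schmidt. The set*
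$$\Lambda_r=\operatorname{spec}(\widehat{\boldsymbol\Sigma}_r)\setminus\operatorname{supp}(\mu_r)$$
*consists of isolated eigenvalues of finite multiplicity. Almost surely,*
$$\operatorname{spec}(\widehat\Sigma_r)\to\operatorname{supp}(\mu_r)\cup\Lambda_r$$
*in Hausdorff distance. If all the spikes $\Theta_1,\dots,\Theta_k$ vanish, then $\Lambda_r$ is empty.*

**Theorem 3.4 (Multiplicities and eigenvector projections).** *In the setting of Theorem 3.3, let $\lambda\in\Lambda_r$ have eigenprojection $\boldsymbol\Pi$. Let $\widehat\Pi$ be the spectral projection of $\widehat\Sigma_r$ for a sufficiently small fixed neighborhood of $\lambda$. Almost surely, $\operatorname{rank}\widehat\Pi=\operatorname{rank}\boldsymbol\Pi$ for large $p$, and*
$$V'\widehat\Pi V\to\mathbf V^*\boldsymbol\Pi\mathbf V.$$

The proof constructs $\hat\sigma$ and $\widehat{\boldsymbol\Sigma}$ by explicit iterations. In the setting of Theorem 3.3 these converge geometrically in operator norm.

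*Remark.* Suppose the bulk is spherical and every $\gamma_t<1$. Each $w_t$ then has the law of a continuous function of a Haar unitary, so $\mathcal A$ embeds in the reduced $C^*$-algebra of a free group. That algebra has no nontrivial projections [PV82]. Since $\hat\sigma_r\in\mathcal A$, the support of $\mu_r$ is an interval. In the limit, therefore, no gap separates the zero REML eigenvalues from the positive part of the bulk.

**Example 3.5.** Take the balanced one-way design with no genetic variance: $\Sigma_1=0$ and $\Sigma_2=\mathrm{Id}+\theta vv'$. Then $\mathbf S_t=\boldsymbol\Sigma_2^{1/2}w_t\boldsymbol\Sigma_2^{1/2}$. The score equations are equivariant under congruence, so $\widehat{\boldsymbol\Sigma}_1=\boldsymbol\Sigma_2^{1/2}\hat\sigma_1\boldsymbol\Sigma_2^{1/2}$. Its nonzero spectrum is that of $\hat\sigma_1+\theta\hat\sigma_1^{1/2}\Omega\Omega^*\hat\sigma_1^{1/2}$. Hence the positive outliers solve
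$$\theta\int\frac{x}{\lambda-x}\,\mu_1(dx)=1.$$
If $\hat\sigma_1$ vanished, (2.3) would give $\hat\sigma_2=a_1w_1+a_2w_2$ and then $w_2-w_1\succeq0$. This is impossible for a nonzero element of trace zero. So $\tau(\hat\sigma_1)>0$, and for large $\theta$ there is a spurious genetic eigenvalue at
$$\lambda=\tau(\hat\sigma_1)\,\theta+O(1).$$
The spurious MANOVA eigenvalues in this model are of order $\sqrt\theta$ [FJS18, Example 3.5].

## 4. Proofs

Section 4.1 constructs the contraction, and Section 4.2 proves Theorem 3.1 in regime (N). Section 4.3 passes to the operator norm. Section 4.4 identifies the global optimum in regime (G). Section 4.5 proves Theorems 3.3 and 3.4 and completes Theorem 3.1. Section 4.6 proves Theorem 3.2.

Statements about the data hold almost surely for large $p$. Constants $C,c>0$ do not depend on $p$. In regime (G) they do not depend on $\gamma_*$ either, except in Section 4.6.

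**Reduction by congruence.** Let $S^\circ$ be (2.1) with $\Sigma^\circ$ in place of $\Sigma$ and the same $W_t$. Let $\widehat\Sigma^\circ$ be its REML estimator. Both the minimization of $\mathcal L$ and (2.3) are equivariant under $(A,S)\mapsto(RAR,RSR)$. We apply this with $R=(\Sigma_k^\circ)^{-1/2}$, and with $\sigma_k^{-1/2}$ in the limit, and keep the same names for the transformed objects.

Now $\Sigma^\circ=D$ with $D_k=\mathrm{Id}$, and $\Sigma_r-D_r\succeq0$ has bounded trace. Moreover,
$$S_t=R_tW_tR_t',\qquad S_t^\circ=R_t^\circ W_t(R_t^\circ)',\qquad\|R_t-R_t^\circ\|_{\rm HS}\le C. \tag{4.1}$$
Here $R_t$ and $R_t^\circ$ are $R$ times the original square roots in (2.1). They satisfy $R_tR_t'=\Gamma_t(\Sigma)$ and $R_t^\circ=\Gamma_t(D)^{1/2}O_t$ with $O_t$ deterministic and orthogonal.

We use repeatedly the standard inequality for self-adjoint $x,y$,
$$\|f(x)-f(y)\|_{\rm HS}\le\operatorname{Lip}(f)\,\|x-y\|_{\rm HS}. \tag{4.2}$$
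It also holds for bounded operators with Hilbert–Schmidt difference [BS03], and in $\mathcal M$ with the norm $\tau(x^*x)^{1/2}$.

### 4.1. A contraction for the score equations

**Lemma 4.1.** *Let the design be nested, and let $S_t\succeq0$ and $A_r\succeq0$ belong to a unital $C^*$-algebra, with $A_k$ invertible. Write $\Gamma_t=\Gamma_t(A)$, $P_t=\Gamma_t^{-1}$, $P_0=0$, and*
$$x_r=P_r-P_{r-1}\succeq0,\qquad M_r=\sum_{t\ge r}a_t(S_t-\Gamma_t).$$
*Then $A$ solves (2.3) if and only if $M_r\succeq0$ and $M_rx_r=0$ for all $r$. Every solution satisfies*
$$a_kS_k\preceq\Gamma_k\preceq\dots\preceq\Gamma_1\preceq a_1^{-1}\sum_ta_tS_t. \tag{4.3}$$

*Proof.* Put $N_r=\sum_{t\le r}a_t(\Gamma_t-S_t)$. The identity $G_r=c_rP_rN_rP_r$ holds for $r=1$. Suppose it holds for some $r<k$. Since $x_{r+1}=c_rP_rA_rP_{r+1}$, the conditions $G_rA_r=0$ and $N_rx_{r+1}=0$ are equivalent. Under either one, $P_rN_rP_r=P_{r+1}N_rP_{r+1}$, which gives the identity for $r+1$.

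As $A_k$ is invertible, (2.3) is therefore equivalent to $N_k=0$ together with $N_r\succeq0$ and $N_rx_{r+1}=0$ for $r<k$. This is the stated system, because $x_1$ is invertible, $M_1=-N_k$, and $M_{r+1}=N_r-N_k$.

The upper bound in (4.3) follows from $N_k=0$. For the lower bound, $G_k=0$ gives
$$a_kP_kS_kP_k\preceq\sum_ta_tP_tS_tP_t=\sum_ta_tP_t\preceq P_k.\qquad\square$$

We now define a map $F(x)=F(x;\Sigma,S)$ on all self-adjoint $k$-tuples $x$.

*Regime (N).* Since $\gamma_k<1$, both $W_k$ and $w_k$ are bounded below. Choose $B$ so that (4.3) forces $\operatorname{spec}(P_t)\subset[1/B,B]$ for each of the data $S,S^\circ,s,\mathbf S$. Let $h(u)=1/u$ on $[1/B,B]$, continued along its tangent lines, so that $-C\le h'\le-c$. Set
$$F_r(x)=\sum_{t\ge r}a_t\big(S_t-h(x_1+\dots+x_t)\big).$$
In this regime we call every pair $(\Sigma,S)$ admissible.

*Regime (G).* Call $(\Sigma,S)$ admissible if
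$$0\preceq\Sigma_r\preceq C_0^2\mathrm{Id},\qquad\Sigma_k\succeq\mathrm{Id},\qquad\|S_t-\Gamma_t(\Sigma)\|\le\varepsilon.$$
Let $\chi$ be the projection of $\mathbb R$ onto $[-\varepsilon,\varepsilon]$, and let $\psi(u)=u-\chi(u)$. Set
$$F(x)=G\big(\Sigma+\chi(x-\Sigma);S\big)+b\,\psi(x-\Sigma).$$
The constants $\varepsilon$ and $b$ depend only on $\kappa$ and $C_0$, and are chosen in the next proof. Since $\|W_t-\mathrm{Id}\|$ and $\|w_t-1\|$ are at most $8\sqrt{\gamma_*}$, our four data sets are admissible, with their population parameters, when $\gamma_*$ is small.

**Lemma 4.2.** *There are $\eta>0$ and $\rho\in(0,1)$ such that $T(x;\Sigma,S)=(x-\eta F(x))_+$ satisfies*
$$\|T(x;\Sigma,S)-T(\tilde x;\tilde\Sigma,\tilde S)\|_{\rm HS}\le\rho\|x-\tilde x\|_{\rm HS}+C\|(\Sigma,S)-(\tilde\Sigma,\tilde S)\|_{\rm HS} \tag{4.4}$$
*for admissible pairs. Its fixed points are the solutions of $x_r\succeq0$, $F_r(x)\succeq0$, $F_r(x)x_r=0$. The same holds in $\mathcal M$, and on $\mathcal H$ for Hilbert–Schmidt differences.*

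*Proof.* By (4.2), $F$ is jointly Lipschitz in $(x,\Sigma,S)$. In regime (G) this uses that every factor in (2.2) has bounded norm when $\varepsilon$ is small. We claim that, for fixed data,
$$\langle F(x)-F(\tilde x),x-\tilde x\rangle\ge c\|x-\tilde x\|_{\rm HS}^2. \tag{4.5}$$

In regime (N), put $P_t=x_1+\dots+x_t$. The left side of (4.5) equals $-\sum_ta_t\langle h(P_t)-h(\tilde P_t),P_t-\tilde P_t\rangle$. Applying (4.2) to $h(u)+Cu$, which has Lipschitz constant at most $C-c$, proves the claim.

In regime (G), consider the convex set $\|A-\Sigma\|\le\varepsilon$. There, the derivative of $G$ in a direction $H$, paired with $H$, is
$$\sum_ta_t\operatorname{Tr}\big[(\Gamma_t(A)^{-1}\Gamma_t(H))^2\big]+O(\varepsilon)\|H\|_{\rm HS}^2.$$
Since $\kappa$ has rank $k$, this is at least $c\|H\|_{\rm HS}^2$ for small $\varepsilon$. Let $u$ and $v$ be the increments of $\chi(x-\Sigma)$ and $\psi(x-\Sigma)$, so that $u+v=x-\tilde x$. The function $\chi-\psi$ is 1-Lipschitz, so $\|u-v\|_{\rm HS}\le\|u+v\|_{\rm HS}$, that is, $\langle u,v\rangle\ge0$. The left side of (4.5) is thus at least
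$$c\|u\|_{\rm HS}^2-C\|u\|_{\rm HS}\|v\|_{\rm HS}+b\|v\|_{\rm HS}^2.$$
Taking $b$ large proves the claim.

By (4.5), $x\mapsto x-\eta F(x)$ has squared Lipschitz constant at most $1-2c\eta+C\eta^2$. For small $\eta$ this and (4.2) give (4.4). The description of the fixed points is the uniqueness of the decomposition of $x_r-\eta F_r(x)$ into positive and negative parts. $\square$

The uniqueness assertions for $\hat\sigma$ and $\widehat{\boldsymbol\Sigma}$ follow, since every solution in question gives a fixed point of $T$. In regime (N) this is Lemma 4.1. In regime (G) take $\varepsilon_*=\varepsilon/C_0$, so that after the congruence $F=G$ at any such solution.

For matrices, let $x^\infty(\Sigma,S)$ be the fixed point and $x^j(\Sigma,S)$ the $j$th iterate started at 0. By (4.4), these are Lipschitz in $(\Sigma,S)$ uniformly in $j$. For bounded data,
$$\|x^\infty-x^j\|_{\rm HS}\le C\rho^j\sqrt p. \tag{4.6}$$
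From now on we abbreviate $x=x^\infty(\Sigma,S)$ and $x^\circ=x^\infty(D,S^\circ)$.

### 4.2. The bulk in nested designs

Since $P_t\preceq P_k$ and $S_k\succeq c\,\mathrm{Id}$, we have $\mathcal L\ge\sum_ta_t(c\operatorname{Tr}P_t-\log\det P_t)$. So a minimizer exists. By Lemmas 4.1 and 4.2 it is unique, and
$$\Gamma_t(\widehat\Sigma)=h(x_1+\dots+x_t),\qquad0\preceq x_r\preceq B\,\mathrm{Id}. \tag{4.7}$$

Independent white Wishart matrices are almost surely asymptotically free from each other and from bounded deterministic matrices ([CS06] and Gaussian concentration). With (4.1), this shows that $(\Sigma,S,R)$ converges in moments to its counterpart in $\mathcal A$.

For fixed $j$, the tuple $y^j=\min(x^j,B)$ is formed from $S$ by finitely many linear combinations and continuous functions. By polynomial approximation, it converges in moments, jointly with $(\Sigma,S,R)$, to the same expression in $s$. Also $\|y^j-x\|_{\rm HS}\le C\rho^j\sqrt p$ by (4.2) and (4.6). The limits of the $y^j$ therefore form a norm-bounded Cauchy sequence in $L^2(\tau)$, which converges to an element of $\mathcal M^k$.

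Mixed moments of norm-bounded matrices are Lipschitz for $p^{-1/2}\|\cdot\|_{\rm HS}$. Hence $x$ converges jointly in moments to this element. By (4.7), $\widehat\Sigma$ converges jointly in moments to some $\hat\sigma\in\mathcal M^k$. The matrices $\Gamma_t(\widehat\Sigma)$ are uniformly invertible and $\tau$ is faithful, so (2.3) passes to the limit. Undoing the congruence proves Theorem 3.1 in regime (N).

### 4.3. Convergence in operator norm

We prove the following lemma in Appendix A. There and in this subsection, $X$ denotes an $N\times N$ GOE matrix with off-diagonal variance 1 and diagonal variance 2.

**Lemma 4.3.** *Partition $\{1,\dots,N\}$ into blocks of size at least $q$, so that $\{1,\dots,p\}$ is a union of blocks. Let $\Phi(X)$ be a symmetric $p\times p$ matrix, viewed as the upper-left corner of an $N\times N$ matrix. Suppose that $\Phi(OXO')=O\Phi(X)O'$ for every block-diagonal orthogonal $O$. Suppose also that, for some $u\le1$ and all $X,\tilde X$,*
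$$\|\Phi(X)-\Phi(\tilde X)\|_{\rm HS}\le p^{-1/2}\|X-\tilde X\|_{\rm HS},\qquad\|\Phi(X)\|_{\rm HS}\le u\sqrt q.$$
*Then, for a universal constant $C$ and all $z>0$,*
$$\mathbb P\big[\|\Phi(X)\|>Cu^{1/4}+z\big]\le e^{-pz^2/4}.$$

A non-spherical bulk need not have any such symmetry. We restore it by approximating the bulk with step functions at all scales.

**Proposition 4.4.** *Under Assumption 2.2(b), almost surely for every $j$,*
$$\limsup_{p\to\infty}\|x^\circ-x^j(D,S^\circ)\|\le C\rho^{cj}. \tag{4.8}$$
*In regime (G), also $\limsup_{p\to\infty}\|x^\circ-D\|\le C\gamma_*^{\,c}$.*

*Proof.* Absorbing deterministic rotations into the $Z_t$, we may take $D$ diagonal and $S_t^\circ=\Gamma_t(D)^{1/2}W_t\Gamma_t(D)^{1/2}$. Let $g_t$ project $\mathbb R$ onto $[(1-2\sqrt{\gamma_t})_+^2,(1+2\sqrt{\gamma_t})^2]$. For large $p$ we have $g_t(W_t)=W_t$, so we may replace $W_t$ by $g_t(W_t)$. The data are then always bounded and admissible.

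Realize $(Z_1,\dots,Z_m)$ as the upper-right $p\times\sum_td_t$ corner of $X$, with $N=p+\sum_td_t$. Applying (4.2) to $z\mapsto g_t(z^2)$ and the symmetric dilation of $Z_t/\sqrt{d_t}$ shows that $g_t(W_t)$ is $Cp^{-1/2}$-Lipschitz in $X$.

Let $\Psi(D,X)$ be one component of $x^\circ-x^j$ or, in regime (G), of $x^\circ-D$. In Hilbert–Schmidt norm it is $C$-Lipschitz in $D$ and $Cp^{-1/2}$-Lipschitz in $X$. Furthermore,
$$\|\Psi\|_{\rm HS}\le C\zeta\sqrt p,$$
with $\zeta=\rho^j$ in the first case and $\zeta=\sqrt{\gamma_*}$ in the second. The first bound is (4.6). The second holds because $D$ is the fixed point for the data $S_t=\Gamma_t(D)$. It suffices to show that $\limsup\|\Psi\|\le C\zeta^{\omega/8}$.

Halve each interval of Assumption 2.2(b) $l$ times, as evenly as possible, for $0\le l\le J=\lfloor(1-\omega/2)\log_2p\rfloor$. Let $D^{(l)}$ replace the entries of $D$ on each resulting block by the first entry of that block. The blocks have size comparable to $2^{-l}p$. The oscillations of $D_r$ on the blocks have bounded sum by monotonicity, and each is at most $C2^{-\omega l}$. Hence
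$$\|D-D^{(l)}\|_{\rm HS}^2\le Cp\,2^{-(1+\omega)l}.$$
At $l=J$ this is $O(p^{-\omega(1-\omega)/2})$. Therefore, in operator norm, $\Psi(D,X)=\sum_{l=0}^J\Phi_l+o(1)$, where
$$\Phi_0=\Psi(D^{(0)},X),\qquad\Phi_l=\Psi(D^{(l)},X)-\Psi(D^{(l-1)},X).$$

The function $\Phi_l$ is equivariant for the partition formed by the level-$l$ blocks and $m$ further blocks of sizes $d_t$. The smallest block has size $q_l\ge c2^{-l}p$, so
$$\|\Phi_l\|_{\rm HS}^2/q_l\le C\min(\zeta^22^l,\,2^{-\omega l}).$$
Apply Lemma 4.3 to $\Phi_l/C$ with $z=p^{-1/4}$. A union bound over $l$ and the Borel–Cantelli lemma give
$$\limsup_{p\to\infty}\|\Psi\|\le C\sum_{l\ge0}\min(\zeta^22^l,2^{-\omega l})^{1/8}\le C\zeta^{\omega/8}.\qquad\square$$

### 4.4. The global optimum in non-nested designs

**Lemma 4.5.** *Suppose that $\hat A$ solves (2.3), with $\|\hat A\|\le C$ and $\hat\Gamma_t=\Gamma_t(\hat A)\succeq c\,\mathrm{Id}$. If $\delta=\max_t\|S_t-\hat\Gamma_t\|$ is below a sufficiently small constant, then $\hat A$ is the unique global minimizer of $\mathcal L$.*

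*Proof.* Let $A$ be any feasible tuple. Write $\Gamma_t=\Gamma_t(A)$ and
$$H_t=\hat\Gamma_t^{1/2}\Gamma_t^{-1}\hat\Gamma_t^{1/2},\qquad\varphi(z)=z-1-\log z,\qquad\mathcal K=\sum_ta_t\operatorname{Tr}\varphi(H_t).$$
Then
$$\mathcal L(A)-\mathcal L(\hat A)=\mathcal K+\sum_ta_t\operatorname{Tr}\big[(S_t-\hat\Gamma_t)(\Gamma_t^{-1}-\hat\Gamma_t^{-1})\big]. \tag{4.9}$$

We linearize the last term away from the directions where $A$ is far from $\hat A$. Set
$$B_t=\hat\Gamma_t^{1/2}(H_t^{-1}-\mathrm{Id})\mathbf 1_{[1/2,2]}(H_t)\hat\Gamma_t^{1/2}.$$
Let $\Pi$ project onto the common kernel of the matrices $\Gamma_t-\hat\Gamma_t-B_t$. Since $\varphi\ge c$ outside $[1/2,2]$, the corank of $\Pi$ is at most $C\mathcal K$. As $\|B_t\|\le C$, the matrix
$$B_t-\Pi(\Gamma_t-\hat\Gamma_t)\Pi=B_t-\Pi B_t\Pi$$
has nuclear norm at most $C\mathcal K$. So does $\Gamma_t^{-1}-\hat\Gamma_t^{-1}+\hat\Gamma_t^{-1}B_t\hat\Gamma_t^{-1}$, because
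$$\big|z-1+(z^{-1}-1)\mathbf 1_{[1/2,2]}(z)\big|\le C\varphi(z)\qquad(z>0).$$

Writing $\hat G_r=G_r(\hat A;S)$, the sum in (4.9) is therefore
$$\sum_r\operatorname{Tr}\big[\hat G_r\,\Pi(A_r-\hat A_r)\Pi\big]+O(\delta\mathcal K).$$
Here $\operatorname{Tr}[\hat G_r\Pi A_r\Pi]\ge0$. Since $\hat G_r\hat A_r=0$ and $\|\hat G_r\|\le C\delta$,
$$\operatorname{Tr}[\hat G_r\Pi\hat A_r\Pi]=\operatorname{Tr}[\hat G_r(\Pi\hat A_r\Pi-\hat A_r)]=O(\delta\mathcal K).$$
Thus $\mathcal L(A)-\mathcal L(\hat A)\ge(1-C\delta)\mathcal K$. Finally, $\mathcal K>0$ unless $A=\hat A$, because $\kappa$ has rank $k$. $\square$

**Proposition 4.6.** *In regime (G), $\widehat\Sigma=x$, $\widehat\Sigma^\circ=x^\circ$, and $\|x-\Sigma\|\le C\gamma_*^{\,c}$.*

*Proof.* By Proposition 4.4, some $\delta=C\gamma_*^{\,c}$ bounds both $\|x^\circ-D\|$ and $\|W_t-\mathrm{Id}\|$. Take $\gamma_*$ so small that $\delta\le\varepsilon$. Then $x^\circ$ solves the score equations for $S^\circ$. Put $G^\circ=G(x^\circ;S^\circ)$ and $y=x^\circ+\Sigma-D\succeq0$. We have $F(y;\Sigma,S)=G(y;S)$ and
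$$\Gamma_t(y)-S_t=\Gamma_t(x^\circ-D)-R_t(W_t-\mathrm{Id})R_t'.$$
The same formula with $R_t^\circ$ in place of $R_t$ gives $\Gamma_t(x^\circ)-S_t^\circ$. Together with (4.1) and $\|y-x^\circ\|_{\rm HS}\le C$, these yield
$$\|G^\circ\|\le C\delta,\qquad\|F(y)-G^\circ\|_{\rm HS}\le C\delta.$$

Now $\langle F(x),x-y\rangle\le0$, $\langle G^\circ,x\rangle\ge0$, and $\langle G^\circ,y\rangle=\langle G^\circ,\Sigma-D\rangle\le C\delta$. So (4.5) gives
$$c\|x-y\|_{\rm HS}^2\le-\langle F(y),x-y\rangle\le C\delta\|x-y\|_{\rm HS}+C\delta.$$
Hence $\|x-\Sigma\|\le C\sqrt\delta$. For small $\gamma_*$ it follows that $F(x)=G(x;S)$, and Lemma 4.5 applies to both $x$ and $x^\circ$. $\square$

We take $\gamma_*$ small enough that, in the original coordinates, both estimators are within $\varepsilon_*$ of their population parameters.

### 4.5. Outlier eigenvalues and eigenvectors

We first describe limits of polynomials, in the original coordinates. Under Assumption 2.2(a), almost surely for every $Q$,
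$$\|Q(\Sigma^\circ,W)\|\to\|Q(\sigma,w)\|,\qquad V'Q(\Sigma^\circ,W)V\to\tau(Q(\sigma,w))\,\mathrm{Id}_L. \tag{4.10}$$

For the first limit we use the strong asymptotic freeness theorem of [FSW21, Section 4]. It states that if deterministic matrices converge, in the traces and norms of all polynomials, to a family in a $C^*$-algebra with faithful trace, then the same holds almost surely after adjoining a normalized GOE matrix. The limit of the GOE matrix is a free semicircular element. Apply this to $\Sigma^\circ\oplus0$ and the projections onto blocks of sizes $p,d_1,\dots,d_m$, with the $Z_t$ realized as blocks of the GOE matrix.

For the second limit, Wick's formula expresses $\mathbb EQ(\Sigma^\circ,W)$ as a combination of finitely many words in $\Sigma^\circ$ with bounded coefficients. Assumption 2.2(a) then gives $V'(\mathbb EQ)V-(\operatorname{tr}\mathbb EQ)\mathrm{Id}_L\to0$. Gaussian concentration, after replacing $W_t$ by $g_t(W_t)$, completes the proof of (4.10).

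Fix a realization on which all the preceding almost sure statements hold. Bounded sequences of $p\times p$ matrices, modulo sequences tending to zero in norm, form a $C^*$-algebra with norm $\limsup_p\|\cdot\|$. Inside it, define:

- $\mathcal B$, the unital $C^*$-algebra generated by $\Sigma^\circ$ and $W$;
- $\mathcal C$, the $C^*$-algebra generated by $\mathcal B$ and the sequences $VEV'$ with $E\in\mathbb C^{L\times L}$;
- $\mathcal I$, the closed ideal of $\mathcal C$ generated by the $VEV'$.

**Lemma 4.7.** *There is a unital $*$-homomorphism $\operatorname{Lim}$ from $\mathcal C$ to the bounded operators on $\mathcal H$ that sends $\Sigma_r^\circ,W_t,VEV'$ to $\sigma_r,w_t,\mathbf VE\mathbf V^*$. It has the following properties.*

*(a) It maps $\mathcal B$ isometrically onto $\mathcal A$, and $\operatorname{tr}H\to\tau(\operatorname{Lim}H)$ for $H\in\mathcal B$.*

*(b) $V'HV\to\mathbf V^*(\operatorname{Lim}H)\mathbf V$ for $H\in\mathcal C$.*

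*(c) If $H\in\mathcal I$ is self-adjoint, then $\operatorname{Lim}H$ is compact. For each $i$, the $i$th largest eigenvalue of $H_\pm$ converges to that of $(\operatorname{Lim}H)_\pm$.*

*Proof.* For a polynomial $H$ in the generators of $\mathcal C$, let $\mathbf H$ be the same polynomial in the operators. Splitting each word at its factors $VEV'$, (4.10) gives $V'HV\to\mathbf V^*\mathbf H\mathbf V$. So for a second polynomial $K$,
$$\|\mathbf H\mathbf K\mathbf Ve_1\|=\lim\|HKVe_1\|\le\big(\limsup\|H\|\big)\,\|\mathbf K\mathbf Ve_1\|.$$
The vectors $\mathbf K\mathbf Ve_1$ are dense in $\mathcal H$. Hence $H\mapsto\mathbf H$ is well defined and contractive, and it extends to $\mathcal C$. Parts (a) and (b) follow from (4.10) and asymptotic freeness by approximation.

For (c), Weyl's inequality reduces the claim to the dense set of elements $H=UMU^*$. Here $M$ is a fixed Hermitian matrix and $U=(K_1V,\dots,K_jV)$ for polynomials $K_i$. The nonzero eigenvalues of $H$ are those of $(U^*U)^{1/2}M(U^*U)^{1/2}$. By (b), $U^*U$ converges to the corresponding Gram matrix in $\mathcal H$. $\square$

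*Proof of Theorems 3.3 and 3.4, and of Theorem 3.1 in regime (G).* Since $R,R^{-1}\in\mathcal B$, the congruence preserves $\mathcal B$ and $\mathcal I$. We have $D_r,S_t^\circ\in\mathcal B$ and $(\Sigma,S)\equiv(D,S^\circ)$ modulo $\mathcal I$. The map $T$ is built from sums, products and continuous functional calculus, with convergent coefficients. So every $x^j(D,S^\circ)$ lies in $\mathcal B^k$, and (4.8) shows that $x^\circ\in\mathcal B^k$.

Next, start the iteration for the spiked data at the unspiked solution:
$$y^0=x^\circ,\qquad y^{j+1}=T(y^j;\Sigma,S).$$
Functional calculus commutes with the quotient map by $\mathcal I$, and $T(x^\circ;D,S^\circ)=x^\circ$. By induction, $y^j\equiv x^\circ$ modulo $\mathcal I$. By (4.1) and (4.4), $\|x-x^\circ\|_{\rm HS}\le C$, so
$$\|y^j-x\|\le\|y^j-x\|_{\rm HS}\le C\rho^j,$$
with no factor of $\sqrt p$. Thus $x-x^\circ\in\mathcal I^k$. By (4.7) or Proposition 4.6, and returning to the original coordinates,
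$$\widehat\Sigma_r^\circ\in\mathcal B,\qquad\widehat\Sigma_r-\widehat\Sigma_r^\circ\in\mathcal I,\qquad\|\widehat\Sigma_r-\widehat\Sigma_r^\circ\|_{\rm HS}\le C. \tag{4.11}$$

Put $\hat\sigma=\operatorname{Lim}\widehat\Sigma^\circ\in\mathcal A^k$ and $\widehat{\boldsymbol\Sigma}=\operatorname{Lim}\widehat\Sigma$. They solve the score equations for $s$ and $\mathbf S$, because $\operatorname{Lim}$ is a homomorphism. Their difference is Hilbert–Schmidt by Lemma 4.7(c) and Fatou's lemma. By the uniqueness shown in Section 4.1, they do not depend on the realization. Theorem 3.1 in regime (G) follows from (4.11) and Lemma 4.7(a).

Since $\tau$ is faithful, $\operatorname{spec}(\hat\sigma_r)=\operatorname{supp}(\mu_r)$. Weyl's theorem on compact perturbations gives the stated structure of $\Lambda_r$. Without spikes, $\widehat{\boldsymbol\Sigma}=\hat\sigma$ and $\Lambda_r$ is empty.

Let $f\ge0$ be continuous and vanish on $\operatorname{supp}(\mu_r)$. Then $f(\widehat\Sigma_r^\circ)=0$ in $\mathcal B$ by Lemma 4.7(a). So $f(\widehat\Sigma_r)\in\mathcal I$, with limit $f(\widehat{\boldsymbol\Sigma}_r)$. Take $f$ to be the distance to $\operatorname{supp}(\mu_r)\cup\Lambda_r$. Lemma 4.7(c) gives $\|f(\widehat\Sigma_r)\|\to0$, so all eigenvalues of $\widehat\Sigma_r$ approach this set.

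Now take $f=1$ near some $\lambda\in\Lambda_r$ and $f=0$ near the rest of the set. Then $f(\widehat\Sigma_r)=\widehat\Pi$ for large $p$, and $f(\widehat{\boldsymbol\Sigma}_r)=\boldsymbol\Pi$. Parts (c) and (b) of Lemma 4.7 give Theorem 3.4. In particular, every point of $\Lambda_r$ is approached by eigenvalues of $\widehat\Sigma_r$. So is every point of $\operatorname{supp}(\mu_r)$, by Theorem 3.1. This proves the Hausdorff convergence. $\square$

### 4.6. The dimension of the null space

*Proof of Theorem 3.2.* Set $\xi_r=\widehat\Sigma_r-G_r(\widehat\Sigma;S)$. By (2.3), $\widehat\Sigma=\xi_+$ and $G(\widehat\Sigma;S)=\xi_-$. By Theorem 3.1, the eigenvalue distribution of $\xi_r$ converges to a deterministic law $\nu_r$, whose image under $z\mapsto z_+$ is $\mu_r$. Since $\dim\ker\widehat\Sigma_r$ counts the nonpositive eigenvalues of $\xi_r$, it suffices to show that $\nu_r$ has no atoms. We do so by bounding its logarithmic energy.

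Order the strata so that the first $k$ rows of $\kappa$ are linearly independent, and condition on $S_t$ for $t>k$. Let $\mathcal E$ be the event that REML is unique, $\|S\|\le C$, $\|\widehat\Sigma\|\le C$, and every $\Gamma_t(\widehat\Sigma)\succeq c\,\mathrm{Id}$. Then $\mathbb P[\mathcal E]\to1$.

On $\mathcal E$ we have $\|\xi\|\le C$. The linear system $G(\xi_+;S)=\xi_-$ determines $(S_1,\dots,S_k)$ as a function of $\xi$ that is $C$-Lipschitz in Hilbert–Schmidt norm. This function expands Lebesgue measure by a factor of at most $e^{Cp^2}$.

Since $d_t\ge p+1$, the Wishart matrix $S_t$ has a density. By Stirling's formula, that density is at most $p^{p^2/4}e^{Cp^2}$ on $\{\|S_t\|\le C\}$. The density of a $p\times p$ GOE matrix with off-diagonal variance $1/p$ is at least $p^{p^2/4}e^{-Cp^2}$ on $\{\|\xi_r\|\le C\}$. Consequently, for every Borel set $\mathcal U$ of matrices,
$$\mathbb P[\mathcal E,\ \xi_r\in\mathcal U]\le e^{Cp^2}\,\mathbb P_{\rm GOE}[\mathcal U]. \tag{4.12}$$

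By [BG97], the GOE eigenvalue distribution satisfies a large deviation principle at speed $p^2$, with the lower semicontinuous rate function
$$I(\nu)=\tfrac14\int z^2\,\nu(dz)-\tfrac12\iint\log|z-z'|\,\nu(dz)\,\nu(dz')+\text{const}.$$
Let $\mathcal U$ consist of the matrices whose eigenvalue distribution lies in a given closed neighborhood of $\nu_r$. The left side of (4.12) tends to 1, so the infimum of $I$ over that neighborhood is at most $C$. Shrinking the neighborhood gives $I(\nu_r)\le C$, which excludes atoms. $\square$

## Appendix A. A norm bound for equivariant functions

We prove Lemma 4.3. The idea is that an equivariant function of small rank must have a large gradient, whereas a spectral cutoff around a few separated eigenvalues of $\Phi$ would have a small one. Constants here are universal, and the notation is local to this appendix.

Let the blocks be $I_b$, with sizes $p_b\ge q$ and coordinate projections $\Pi_b$. Call a real $N\times N$ matrix function $H$ *equivariant* if $H(OXO')=OH(X)O'$ for all block-diagonal orthogonal $O$. Let $E_{ij}$ be the matrix units and $\partial_{ij}$ the derivative in the direction $E_{ij}+E_{ji}$. The adjoint of $\partial_{ij}$ under the GOE law is $X_{ij}-\partial_{ij}$. Write
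$$\|H\|_2^2=\mathbb E\|H\|_{\rm HS}^2,\qquad|\nabla H|^2=\sum_{i,j}\|\partial_{ij}H\|_{\rm HS}^2.$$
If $H=\sum_dH_d$ is the Hermite expansion by degree, then $\mathbb E|\nabla H|^2=2\sum_dd\,\|H_d\|_2^2$. Each $H_d$ is equivariant when $H$ is.

### A.1. An approximate isometry that lowers the degree

Define $\delta H=(\delta_bH)_b$ by
$$(\delta_bH)_{sl}=p_b^{-1/2}\sum_{i\in I_b}\partial_{si}H_{il}.$$
Equivalently, $\delta_bH=p_b^{-1/2}\sum_{s,i}E_{si}\Pi_b\,\partial_{si}H$. This sum is unchanged if $(E_{si})$ is replaced by another orthonormal basis of matrices. Hence $\delta_b$ preserves equivariance.

**Lemma A.1.** *If $H$ is equivariant and lies in the Gaussian Sobolev space $W^{1,2}$, then*
$$\Big|\,\|\delta H\|_2^2+\sum_b\frac{\mathbb E(\operatorname{Tr}\Pi_bH)^2}{p_b}-\|H\|_2^2\,\Big|\le\frac{2\|H\|_2^2+\mathbb E|\nabla H|^2}{q}.$$

*Proof.* By truncating the Hermite expansion we may assume that $H$ is a polynomial. For $i,j\in I_b$, differentiating the equivariance along the rotation generated by $E_{ij}-E_{ji}$ gives
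$$\sum_s(X_{js}\partial_{is}-X_{is}\partial_{js})H=[E_{ij}-E_{ji},H].$$
Set $T_b=\sum_{s,l}\sum_{i,j\in I_b}\mathbb E[\partial_{is}H_{jl}\,\partial_{js}H_{il}]$. Integrate by parts in both $p_b\|\delta_bH\|_2^2$ and $T_b$. The second derivatives cancel, leaving
$$p_b\|\delta_bH\|_2^2-T_b=\sum_l\sum_{i,j\in I_b}\mathbb E\big[H_{jl}\,[E_{ij}-E_{ji},H]_{il}\big].$$
For $j\in I_b$,
$$\sum_{i\in I_b}[E_{ij}-E_{ji},H]_{il}=(p_b-1)H_{jl}-\mathbf 1\{j=l\}\operatorname{Tr}\Pi_bH+\mathbf 1\{l\in I_b\}H_{lj}.$$
Therefore
$$p_b\|\delta_bH\|_2^2=(p_b-1)\|\Pi_bH\|_2^2-\mathbb E(\operatorname{Tr}\Pi_bH)^2+\mathbb E\operatorname{Tr}\big[(\Pi_bH)^2\big]+T_b.$$
By Cauchy–Schwarz, $|\mathbb E\operatorname{Tr}[(\Pi_bH)^2]|\le\|\Pi_bH\|_2^2$ and $\sum_b|T_b|\le\mathbb E|\nabla H|^2$. Divide by $p_b$ and sum over $b$. $\square$

### A.2. A Nash-type inequality

**Lemma A.2.** *Let $F$ be equivariant and Lipschitz, with $\|F\|\le1$ and $\|F\|_{\rm HS}^2+|\nabla F|^2\le B$ almost everywhere. For every integer $1\le d\le\sqrt q$,*
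$$\|F^2\|_2\le\sqrt{B/d}+Cd\sqrt{(B+d)/q}\,\|F\|_2.$$

*Proof.* Let $K_0$ be the Hermite expansion of $F$ through degree $d$, and put $K_{i+1}=\delta K_i$. We apply $\delta$ to tuples componentwise and sum squared norms. Each $K_i$ has degree at most $d-i$, so $K_{d+1}=0$. Lemma A.1 gives
$$\|K_{i+1}\|_2^2\le\Big(1+\frac{2+2d}{q}\Big)\|K_i\|_2^2.$$
Hence $\|K_i\|_2\le e^2\|F\|_2$ for all $i\le d$.

For $K=K_i$, the product rule and Cauchy–Schwarz give
$$\|\delta(KF)-(\delta K)F\|_2^2\le\frac Bq\|K\|_2^2,\qquad\sum_b\frac{\mathbb E(\operatorname{Tr}\Pi_bKF)^2}{p_b}\le\frac Bq\|K\|_2^2,$$
$$\mathbb E|\nabla(KF)|^2\le(4d+2B)\|K\|_2^2.$$
For the first bound, note that the $(s,l)$ entry of $\delta_b(KF)-(\delta_bK)F$ is $p_b^{-1/2}\sum_{a\in I_b}\sum_jK_{aj}\,\partial_{sa}F_{jl}$.

Applying Lemma A.1 to $K_iF$ and taking square roots,
$$\|K_iF\|_2\le\|K_{i+1}F\|_2+C\sqrt{(B+d)/q}\,\|F\|_2.$$
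Sum this over $0\le i\le d$. Finally, $\|F^2-K_0F\|_2\le\|F-K_0\|_2\le\sqrt{B/d}$. $\square$

### A.3. Proof of Lemma 4.3

By (4.2) we may replace $\Phi$ by $|\Phi|$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_p\ge0$. We claim that, for a universal $c_0\le1/2$,
$$\Delta_j:=\mathbb E(\lambda_j-\lambda_{2j})\le C(j/q)^{1/6}\qquad(1\le j\le c_0q). \tag{A.1}$$

Since $q\le p$, this is immediate if $\Delta_j<8p^{-1/2}$. Otherwise put $\eta=\min(\Delta_j/2,1)$. The Poincaré inequality gives $\operatorname{Var}(\lambda_j-\lambda_{2j})\le8/p$, so $\lambda_j-\lambda_{2j}\ge\eta$ with probability at least $1/2$. Define
$$F=f(\Phi-\lambda_{2j}\mathrm{Id}_p),\qquad f(z)=\min(z_+/\eta,1).$$
This function is equivariant, has norm at most 1 and rank less than $2j$, and satisfies $\|F^2\|_2^2\ge j/2$.

*The gradient of $F$.* Consider two arguments with $\lambda_{2j}\ge\tilde\lambda_{2j}$. Changing first the matrix and then the shift gives
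$$\|F-\tilde F\|_{\rm HS}\le\eta^{-1}\big(\|\Phi-\tilde\Phi\|_{\rm HS}+\sqrt{2j}\,|\lambda_{2j}-\tilde\lambda_{2j}|\big).$$
Fix a point where $F$ and $\lambda_{2j}$ are differentiable. The differential $\mathrm dF$ has norm at most $1/(\eta\sqrt p)$ on $\ker\mathrm d\lambda_{2j}$. In the one remaining direction its norm is at most $(1+\sqrt{2j})/(\eta\sqrt p)$.

Every matrix in the range of $\mathrm dF$ has rank at most $4j$, being a limit of difference quotients. The range therefore has dimension at most $4jp$, by the following argument of Flanders [Fla62]. Take $A$ of maximal rank in the range. For any other $A_1$ in the range, the Schur complement of the $\operatorname{col}(A)$ block in $A+zA_1$ vanishes for small $z$. Its first-order term is the compression of $A_1$ to $\ker A$, so that compression is zero. The symmetric matrices with this property form a space of dimension at most $p\operatorname{rank}A$.

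Since $|\nabla F|^2$ is four times the squared Hilbert–Schmidt norm of $\mathrm dF$,
$$|\nabla F|^2\le4\cdot\frac{4jp+(1+\sqrt{2j})^2}{\eta^2p}\le\frac{40j}{\eta^2}.$$

*Proof of (A.1).* Put $M=42/\eta^2$, $B=jM$, and $d=\lceil8M\rceil$. If $d\le\sqrt q$, Lemma A.2 gives
$$\sqrt{j/2}\le\sqrt{j/8}+CM\sqrt{jM/q}\,\sqrt j,$$
so $M^3j/q\ge c$. If $d>\sqrt q$, the same conclusion is immediate. Thus $\eta\le C(j/q)^{1/6}$. For $c_0$ small this is less than 1, so $\eta=\Delta_j/2$, and (A.1) follows.

*Conclusion.* Sum (A.1) over powers of two and use $\lambda_j\le\|\Phi\|_{\rm HS}/\sqrt j$. For any power of two $j\le c_0q$, this gives
$$\mathbb E\lambda_1\le C(j/q)^{1/6}+u\sqrt{q/j}.$$
If $c_0u^{3/2}q\ge1$, take the largest power of two not exceeding $c_0u^{3/2}q$, which gives $\mathbb E\lambda_1\le Cu^{1/4}$. Otherwise $\lambda_1\le u\sqrt q\le c_0^{-1/2}u^{1/4}$ deterministically. Finally, $\lambda_1$ is a $\sqrt{2/p}$-Lipschitz function of a standard Gaussian vector, so Gaussian concentration gives the tail bound. $\square$
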